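\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\PaB}{\mathrm{PaB}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\id}{id}

\title{The cohomological dimension of the pro-$p$\\ Grothendieck--Teichm\"uller group}
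\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every prime $p$, the pro-$p$ Grothendieck--Teichm\"uller group has finite virtual cohomological dimension, at most $p$. More precisely, we filter the kernel of its cyclotomic character in such a way that the associated graded Lie algebra embeds into that of the pure braid group on $p+1$ strands. This extends to all primes a mechanism which, at the prime $2$, underlies the recent proof of the Deligne--Drinfeld conjecture. The same bound follows for the Galois group cut out by the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$, whether or not $p$ is regular.
\end{abstract}

\section{Introduction}

This paper concerns the structure of the automorphism group of a completed operad. Horel \cite{Hor17} identified the derived automorphisms of the profinite completion of the little $2$-discs operad with the Grothendieck--Teichm\"uller group, and Boavida de Brito, Horel and Robertson \cite{BHR19} did the same for the framed operad. Blom and Moerdijk \cite{BM23} then constructed a model category in which such completions and their derived automorphisms can be formed in general. Much of the interest in these results comes from arithmetic: the group in question receives a map from $\Gal(\overline\Q/\Q)$, and one wants to know how closely it resembles a Galois group.

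We study this question one prime at a time. The relevant group is Drinfeld's pro-$p$ Grothendieck--Teichm\"uller group $\GT_p$ \cite{Dri91}. It is the automorphism group of the pro-$p$ completion of the operad of parenthesized braids, and in this way it acts on the $p$-completed little discs operad \cite{BH21}. There is a homomorphism
\begin{equation}\label{eq:galois}
\Gal(\overline\Q/\Q)\longrightarrow \GT_p,
\end{equation}
whose kernel is that of the outer Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$; see \cite{Iha94}. Write $\Omega_p$ for the fixed field of this kernel. It is a classical problem whether \eqref{eq:galois} is surjective, and Ihara asked whether $\Omega_p$ is the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$ (cf.\ \cite{Iha02}). If both answers are positive, then $\GT_p$ has virtual cohomological dimension at most $2$. Its definition, however, only exhibits $\GT_p$ as a closed subgroup of the automorphism group of a free pro-$p$ group, and gives no evident control over its cohomology. Our main result is that its cohomological dimension is indeed virtually finite. Let $\lambda\colon\GT_p\to\Z_p^\times$ denote the cyclotomic character and $\GT_p^1$ its kernel.

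\begin{theoremA}\label{thm:A}
For every prime $p$, the group $\GT^1_p$ is a pro-$p$ group of cohomological dimension at most $p-1$. Consequently, $\cd_p\GT_p\le p$ if $p$ is odd, while $\GT_2$ has virtual cohomological dimension at most $2$.
\end{theoremA}

We deduce this from a comparison between the automorphisms of the operad and a single braid group. Write $P_n$ for the pure braid group on $n$ strands and $\gr P_n$ for the graded restricted Lie algebra over $\F_p$ defined by its Zassenhaus filtration. This is the restricted form of the Drinfeld--Kohno Lie algebra.

\begin{theoremA}\label{thm:B}
For every prime $p$, there is a filtration of $\GT_p^1$ by open normal subgroups with trivial intersection whose associated graded restricted Lie algebra embeds into
\[
\ker\bigl(\gr P_{p+1}\longrightarrow \gr P_2\bigr),
\]
where the map forgets all but two strands.
\end{theoremA}

Since $\Gal(\Omega_p/\Q)$ is a closed subgroup of $\GT_p$, we also obtain an arithmetic statement.

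\begin{theoremA}\label{thm:C}
For every prime $p$, the group $\Gal(\Omega_p/\Q(\mu_{p^\infty}))$ has cohomological dimension at most $p-1$.
\end{theoremA}

For odd regular primes, the group in Theorem~\ref{thm:C} is known to be free by work of Sharifi \cite{Sha02} and Brown \cite{Bro12}. Our proof uses no arithmetic and does not distinguish regular from irregular primes.

The closest earlier work is the proof by OpenAI \cite{Ope26} of the Deligne--Drinfeld conjecture, which states that the rational Grothendieck--Teichm\"uller Lie algebra is free on one generator in each odd weight at least $3$. In the form given to it by Willwacher \cite{Wil26}, that proof embeds the Grothendieck--Teichm\"uller Lie algebra over $\F_2$ into a free Lie algebra on two generators, by means of an explicit representation in characteristic $2$. Markarian \cite{Mar26} discusses it in terms of the pro-$2$ group. For $p=2$, the kernel in Theorem~\ref{thm:B} is free on two generators, so we recover a group-theoretic form of this embedding, and we claim no novelty in that case. For odd $p$, we are not aware of any earlier bound on the cohomological dimension of $\GT_p$.

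Let us describe the argument. An element $\sigma$ of $\GT_p^1$ acts on the pro-$p$ fundamental group of any disc with parenthesized punctures. Starting from a disc with two punctures, we pass to the $p$-fold cyclic cover branched at one of them, which is a disc with $p+1$ punctures. We then prove two facts.
\begin{enumerate}
\item If $\sigma$ is trivial to order $d$ on the cover, then it is trivial to order $d+1$ on the base.
\item If $\sigma$ is trivial to order $m$ on the base, then on the cover it agrees to order $m$ with a pure braid.
\end{enumerate}
Together they say that the leading term of $\sigma$ on the cover is always the leading term of a braid.

The idea of comparing the filtration on the base with the one on a $p$-fold cover is taken from the proof at $p=2$. The use of cyclic covers of genus zero to analyse pro-$p$ Galois actions goes back to Anderson and Ihara \cite{AI88}. Compatibility of the profinite Grothendieck--Teichm\"uller group with such covers appears in Tsujimura's combinatorial Belyi cuspidalization \cite{Tsu20} and, for the double cover, in \cite[\S II]{Sch26}. We prove the second fact directly from the operad structure, by sliding one auxiliary puncture around the cover. This takes the place of the explicit representation, and it is what allows $p$ to be arbitrary.

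We stress that our results fall short of the Galois-theoretic prediction. We do not prove that \eqref{eq:galois} is surjective, and we do not expect the bound in Theorem~\ref{thm:A} to be sharp.

\paragraph{Overview of the paper}
In Section~\ref{sec:prelim} we fix notation and describe the action of $\GT_p^1$ on fundamental groups of punctured discs. Section~\ref{sec:cd} bounds the cohomological dimension of a filtered pro-$p$ group whose Lie algebra consists of leading terms of braids. In Section~\ref{sec:cover} we introduce the cyclic cover, prove the first fact above, and deduce the three theorems from the second. The second fact is proved in Section~\ref{sec:braids}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is a fixed prime. Homomorphisms between profinite groups are continuous, and subgroups of such groups, including commutator subgroups, are closed.

\subsection{Filtered groups}

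A \emph{$p$-filtration} of a group $G$ is a chain of subgroups $G=G_1\supseteq G_2\supseteq\cdots$ with $[G_i,G_j]\subseteq G_{i+j}$ and $G_i^p\subseteq G_{pi}$. The direct sum $\gr G=\bigoplus_d G_d/G_{d+1}$ is then a graded restricted Lie algebra over $\F_p$. We write $u(\mathfrak g)$ for the restricted enveloping algebra of a restricted Lie algebra $\mathfrak g$.

Let $\pi$ be a discrete or pro-$p$ group, and let $I$ be the augmentation ideal of its (completed) group algebra over $\F_p$. The \emph{Zassenhaus filtration} is given by
\[
\pi_d=\{g\in\pi\mid g-1\in I^d\}.
\]
It is preserved by all homomorphisms, and it is contained termwise in every $p$-filtration; see \cite[Ch.~11--12]{DDMS} and \cite{Qui68}.

If $\pi$ is a free pro-$p$ group on $x_1,\dots,x_n$, then
\[
\F_p[[\pi]]=\F_p\langle\!\langle X_1,\dots,X_n\rangle\!\rangle,\qquad x_i=1+X_i.
\]
In this case $\gr\pi$ is the free restricted Lie algebra on the $X_i$, and $u(\gr\pi)$ is the free associative algebra. The Zassenhaus filtration of a finitely generated discrete free group is induced from that of its pro-$p$ completion, and has the same associated graded.

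\begin{lemma}\label{lem:centralizer}
Let $\pi$ be a free pro-$p$ group of finite rank, let $y$ be an element of a basis, and let $r\colon\pi\to\langle y\rangle$ be the retraction that kills the other basis elements. If $gyg^{-1}y^{-1}\in\pi_{m+1}$, then $g\,r(g)^{-1}\in\pi_m$. In particular, $g\in\pi_m\,y^c$ for some integer $c$.
\end{lemma}

\begin{proof}
Replacing $g$ by $g\,r(g)^{-1}$ does not change the commutator, so we may assume $r(g)=1$. Suppose that $g\in\pi_k$ with $1\le k<m$. Write $y=1+Y$, and let $\bar g$ be the term of degree $k$ of $g-1$. The term of degree $k+1$ of the commutator is $\bar gY-Y\bar g$, and it vanishes. A homogeneous noncommutative polynomial of degree $k$ that commutes with $Y$ is a multiple of $Y^k$. Since $r(g)=1$, this multiple is zero, so $g\in\pi_{k+1}$. The first claim follows by induction, and the second since $\pi_m$ is open.
\end{proof}

For $\pi$ free pro-$p$ of finite rank and $d\geq1$, let
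\[
A_d(\pi)=\{\alpha\in\Aut(\pi)\mid \alpha(g)g^{-1}\in\pi_{d+1}\text{ for all }g\in\pi\}.
\]
It suffices to check this condition on topological generators. The $A_d(\pi)$ are open normal subgroups of $\Aut(\pi)$ with trivial intersection. An automorphism $\alpha$ lies in $A_d(\pi)$ precisely if $(\alpha-1)I^k\subseteq I^{k+d}$ for all $k$. The identities
\[
\alpha^p-1=(\alpha-1)^p,\qquad \alpha\beta-\beta\alpha=(\alpha-1)(\beta-1)-(\beta-1)(\alpha-1)
\]
therefore show that the $A_d(\pi)$ form a $p$-filtration of $A_1(\pi)$. In particular, $A_1(\pi)$ is a pro-$p$ group. We denote the associated graded by $\gr A(\pi)$, and omit $\pi$ when it is clear from the context.

\subsection{Punctured discs}

By a disc we mean an oriented closed $2$-disc $D$ with a base point on its boundary. For a finite set $T$ of interior points, let $\pi(D,T)$ be the pro-$p$ completion of $\pi_1(D\setminus T)$. A system of disjoint arcs from the base point to the points of $T$ determines a basis of loops $x_c$, for $c\in T$.

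An automorphism of $\pi(D,T)$ is \emph{special} if it sends each $x_c$ to a conjugate of itself. Special automorphisms lie in $A_1$. For $S\subseteq T$, the \emph{filling map} $\pi(D,T)\to\pi(D,S)$ is the quotient by the loops $x_c$ with $c\notin S$. Every special automorphism descends along it, and if it lies in $A_d$, then so does the induced automorphism.

The pure braid group $P(D,T)$ is the discrete group of isotopy classes of homeomorphisms of $D$ that fix $\partial D$ and $T$ pointwise. It acts on $\pi(D,T)$ by special automorphisms, and we use the same symbol for a braid and the automorphism it induces.

\begin{definition}
An automorphism of $\pi(D,T)$ is \emph{$m$-braided} if it is of the form $\beta a$ with $\beta\in P(D,T)$ and $a\in A_m$.
\end{definition}

Since $A_m$ is open and normal, the $m$-braided automorphisms form an open subgroup of $\Aut(\pi(D,T))$. In particular, any limit of pure braids is $m$-braided. The notion is invariant under homeomorphisms $(D,T)\to(D,T')$ that fix the boundary.

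\subsection{The operad of parenthesized braids}

Let $\PaB$ be the operad in groupoids of parenthesized braids, including its nullary operation; see \cite[Ch.~6]{Fre17}. An object is a parenthesized word $w$ in distinct letters. We picture $w$ as a set $T_w$ of points on the horizontal diameter of a disc $D$, placed in the order prescribed by $w$, with a smaller disc for each pair of parentheses. A morphism $w\to w'$ is a braid joining each letter to itself. Operadic composition inserts a word into a letter, or a braid into a strand. Composition with the nullary operation deletes a strand.

Completing the pure braid groups at $p$ gives an operad in pro-$p$ groupoids. We write $\Aut(w)$ for the automorphism group of $w$ in this completion. The profinite group $\GT_p$ consists of the automorphisms of the completed operad that fix all objects. Such an automorphism is determined by a pair $(\lambda,f)$, with $\lambda\in\Z_p^\times$ and $f$ in the commutator subgroup of the free pro-$p$ group on two generators. It raises the braiding to the power $\lambda$, and it sends the associator $\Phi\colon((12)3)\to(1(23))$ to $\Phi\circ f(x_{12},x_{23})$; see \cite[\S4]{Dri91} and \cite[Ch.~11]{Fre17}. Thus $\GT^1_p$ consists of the automorphisms that are the identity in arity $2$.

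For a word $w$, let $(w\,{*})$ be the word obtained by adding a new letter $*$ on the right, outside all parentheses. Deleting this letter gives an exact sequence
\[
1\to\pi(w)\to\Aut((w\,{*}))\to\Aut(w)\to1,\qquad \pi(w)=\pi(D,T_w),
\]
which is split by inserting a braid into the first strand of a binary word. More generally, this insertion lets a morphism $\gamma\colon w\to w'$ act by conjugation, giving an isomorphism $\gamma_*\colon\pi(w)\to\pi(w')$. For a discrete braid, $\gamma_*$ is induced by the corresponding homeomorphism of $D$. Every $\sigma\in\GT_p$ restricts to an automorphism $\sigma_w$ of $\pi(w)$.

Suppose that $w=u\circ_c v$ is obtained by inserting $v$ into the letter $c$ of $u$, and let $E\subset D$ be the small disc containing the letters of $v$. The inclusion of the complement of $E$ induces a homomorphism $\iota\colon\pi(u)\to\pi(w)$. After choosing an arc from the base point of $D$ to that of $E$, the inclusion of $E$ induces $\kappa\colon\pi(v)\to\pi(w)$. The same arc determines a loop $x_c\in\pi(u)$.

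The following description of the action is standard; compare \cite{AET10} for the pro-unipotent version.

\begin{lemma}\label{lem:action}
Let $\sigma\in\GT_p^1$.
\begin{enumerate}
\item[(a)] For any morphism $\gamma\colon w\to w'$, there is an element $h$ of the commutator subgroup of $\Aut(w)$ such that $\sigma_{w'}\gamma_*=\gamma_*h_*\sigma_w$.
\item[(b)] If $w=u\circ_cv$, then $\sigma_w\iota=\iota\sigma_u$. Moreover, there is a $g\in[\pi(u),\pi(u)]$ such that
\[
\sigma_u(x_c)=gx_cg^{-1}\quad\text{and}\quad
\sigma_w(\kappa(\delta))=\iota(g)\,\kappa(\sigma_v\delta)\,\iota(g)^{-1}
\quad\text{for all }\delta\in\pi(v).
\]
\item[(c)] Each $\sigma_w$ is special and fixes the boundary loop.
\item[(d)] If $\sigma_{(12)}$ is the identity, then so is $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), put $h=\gamma^{-1}\sigma(\gamma)$. Since $\sigma$ commutes with deleting strands and is the identity in arity $2$, all linking numbers of $h$ vanish. Linking numbers compute the abelianization of $\Aut(w)$, so $h$ lies in the commutator subgroup. Finally, $\sigma_{w'}\gamma_*=\sigma(\gamma)_*\sigma_w$.

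For (b), note that $\iota(\delta)=\delta\circ_c\id_v$, which gives the first identity. Let $\eta\colon(u\,{*})\to u\circ_c(c\,{*})$ be the braid in which $*$ travels along the chosen arc and the other letters stay fixed. Then
\[
\kappa(\delta)=(\eta\circ_c\id_v)^{-1}(\id_u\circ_c\,\delta)(\eta\circ_c\id_v).
\]
Deleting $*$ turns $\eta$ into an identity, so $\sigma(\eta)=\eta g^{-1}$ for some $g\in\pi(u)$. The linking numbers of $g$ vanish, so $g\in[\pi(u),\pi(u)]$. Applying $\sigma$ to the displayed equation gives the formula for $\sigma_w\kappa$. The element $g$ does not depend on $v$, and taking $v$ to be a single letter gives the formula for $\sigma_u(x_c)$.

This also shows that $\sigma_w$ is special. Taking $u$ to be a single letter instead, the image of $\iota$ is generated by the boundary loop, and $\sigma_u$ is the identity. This proves (c).

For (d), observe that $\sigma$ then acts trivially on $\Aut(((12)3))=\pi((12))\rtimes\Aut((12))$. On the other hand, it conjugates $x_{23}$ by $f(x_{12},x_{23})$. The elements $x_{12}$ and $x_{23}$ freely generate a free pro-$p$ group, so by Lemma~\ref{lem:centralizer} the element $f$ is a power of the second generator. As $f$ lies in the commutator subgroup, $f=1$.
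\end{proof}

\section{Cohomological dimension of filtered groups}\label{sec:cd}

The results of this section are variants of well-known facts. We include proofs because our groups are not known to be finitely generated and carry filtrations other than the Zassenhaus filtration.

\subsection{From Lie algebras to groups}

\begin{lemma}\label{lem:cd}
Let $G$ be a pro-$p$ group with a $p$-filtration by open subgroups with trivial intersection. If $\F_p$ has projective dimension at most $r$ over $u(\gr G)$, then $\cd G\le r$.
\end{lemma}

\begin{proof}
Put $\Lambda=\F_p[[G]]$. Let $J^k$ be the closed span of the products $(g_1-1)\cdots(g_s-1)$ with $g_i\in G_{d_i}$ and $\sum d_i\ge k$, and put $J^k=\Lambda$ for $k\le0$. This is a multiplicative filtration, and $g\mapsto g-1$ induces a surjection
\begin{equation}\label{eq:jennings}
u(\gr G)\longrightarrow\gr\Lambda.
\end{equation}
If $G$ is finite, then $J^k=0$ for large $k$, because the augmentation ideal is nilpotent and $G_d=1$ for large $d$. Both sides of \eqref{eq:jennings} then have dimension $|G|$, so it is an isomorphism.

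In general, the kernel of $\Lambda\to\F_p[G/G_n]$ is contained in $J^n$, so in degrees below $n$ both sides of \eqref{eq:jennings} depend only on $G/G_n$. Hence \eqref{eq:jennings} is always an isomorphism. It also follows that the $J^k$ form a basis of open neighbourhoods of zero.

The algebra $u(\gr G)$ is connected and finite-dimensional in each degree. The minimal graded free resolution of $\F_p$ therefore has length at most $r$, and each of its terms has finitely many generators in each degree. We lift it to $\Lambda$ one step at a time.

Let $M$ be a profinite $\Lambda$-module with a filtration $M=M^0\supseteq M^1\supseteq\cdots$ by open submodules with trivial intersection, such that $J^kM^l\subseteq M^{k+l}$. Let $L\to\gr M$ be a surjection from a graded free module with generators of degrees $e_i$, finitely many in each degree. Lifts of the images of the generators tend to zero in $M$, so they define a continuous map $\wt L=\prod_i\Lambda\to M$. For the filtration $\wt L^k=\prod_iJ^{k-e_i}$ we have $\gr\wt L=L$. By successive approximation, $\wt L^k\to M^k$ is onto for every $k$. Hence the kernel of $\wt L\to M$, with the induced filtration, has associated graded $\ker(L\to\gr M)$.

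Starting from $M=\F_p$ and repeating this construction, we reach a kernel whose associated graded is zero, and which is therefore zero. We obtain a resolution of $\F_p$ of length at most $r$ by products of copies of $\Lambda$. These are projective profinite modules, so $\cd G\le r$ by \cite[\S4]{Bru66}.
\end{proof}

\subsection{The Lie algebra of the pure braid group}

The next lemma is the mod $p$ form of the Andreadakis equality for pure braids; cf.\ \cite{FR85,Dar21}.

\begin{lemma}\label{lem:braidlie}
Let $T$ be a set of $n\ge2$ interior points of a disc $D$, and write $P=P(D,T)$.
\begin{enumerate}
\item[(a)] A braid lies in $P_d$, the $d$-th term of the Zassenhaus filtration, if and only if it acts on $\pi(D,T)$ by an element of $A_d$. In particular, $\gr P$ is a restricted Lie subalgebra of $\gr A$.
\item[(b)] For $c\in T$, the map $\gr P\to\gr P(D,T\setminus\{c\})$ is surjective, and its kernel is a free restricted Lie algebra.
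\end{enumerate}
\end{lemma}

\begin{proof}
Put $T'=T\setminus\{c\}$ and $P'=P(D,T')$. The kernel $K$ of $P\to P'$ is the free group $\pi_1(D\setminus T',c)$, acting by pushing the point $c$. Choosing a smaller disc that contains $T'$ but not $c$ gives a section $s\colon P'\to P$. Since the $A_d$ form a $p$-filtration and $P$ acts through $A_1$, the group $P_d$ acts through $A_d$.

Suppose that $k\in K$ acts by an element of $A_d$. Pushing $c$ drags the arc defining $x_c$ along the loop $k$. Hence $k(x_c)=gx_cg^{-1}$, where the image of $g$ in $\pi(D,T')$ is $k^{\pm1}$, transported to the base point along that arc. By Lemma~\ref{lem:centralizer}, the element $g$ lies in $\pi(D,T)_d$ up to a power of $x_c$. Filling in $c$, we find that $k\in K_d$.

Now suppose that $\beta\in P$ acts by an element of $A_d$. Then so does its image $\beta'\in P'$, and $\beta'\in P'_d$ by induction on $n$ (the group $P'$ being trivial if $n=2$). Thus $s(\beta')\in P_d$. The braid $\beta s(\beta')^{-1}\in K$ acts by an element of $A_d$, so it lies in $K_d$. We conclude that
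\[
\beta\in K_d\,s(P'_d)\subseteq P_d,
\]
which proves (a). The same argument gives $P_d=K_d\rtimes s(P'_d)$ for every $d$. Hence the map in (b) is split surjective with kernel $\gr K$.
\end{proof}

From now on, $P_n$ again denotes the pure braid group on $n$ strands.

\begin{corollary}\label{cor:cd}
Let $G$ be a pro-$p$ group with a $p$-filtration by open subgroups with trivial intersection, and let $n\ge2$. If $\gr G$ embeds as a restricted Lie algebra into $\mathfrak k=\ker(\gr P_n\to\gr P_2)$, then $\cd G\le n-2$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:braidlie}, the algebra $\mathfrak k$ has a chain of restricted ideals with $n-2$ successive quotients, each of which is a free restricted Lie algebra. Their restricted enveloping algebras are free associative algebras, so they have global dimension $1$. By the Hochschild--Serre spectral sequence, $\F_p$ has projective dimension at most $n-2$ over $u(\mathfrak k)$. By the Poincar\'e--Birkhoff--Witt theorem, $u(\mathfrak k)$ is a free module over $u(\gr G)$, so the same bound holds over $u(\gr G)$. Now apply Lemma~\ref{lem:cd}.
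\end{proof}

\section{The action on a cyclic cover}\label{sec:cover}

\subsection{Lifting the action}

Let $w$ be a word containing a distinguished letter $o$. Define $\chi\colon\pi(w)\to\Z/p$ by $\chi(x_o)=1$ and $\chi(x_c)=0$ for $c\ne o$. Let $\wt D\to D$ be the $p$-fold cyclic cover branched at $o$. It is again a disc, and we fix a base point of $\wt D$ over that of $D$. If $\wt T_w$ denotes the preimage of $T_w$, then
\[
\ker\chi=\pi(\wt D,\wt T_w).
\]

Let $\sigma\in\GT_p^1$. Since $\sigma_w$ is special, it preserves $\chi$ and hence restricts to $\ker\chi$. This restriction is again special. Indeed, a loop about a point of $\wt T_w$ has the form $\ell=ex_c^ke^{-1}$ with $e\in\pi(w)$, where $k=p$ if $c=o$ and $k=1$ otherwise. By Lemma~\ref{lem:action}(b), we have $\sigma_w(x_c)=gx_cg^{-1}$ with $\chi(g)=0$. So $\sigma_w(\ell)$ is the conjugate of $\ell$ by $\sigma_w(e)ge^{-1}$, which lies in $\ker\chi$.

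For every subset $S\subseteq\wt T_w$, filling in the remaining points therefore yields an automorphism
\[
\sigma_{w,S}\in\Aut(\pi(\wt D,S)).
\]

The case of main interest is the word $u=(o\,b)$. We write
\[
F=\pi(u),\qquad U=\ker(\chi\colon F\to\Z/p).
\]
Let $z\in F$ be the boundary loop and let $y=x_b$. Then $F$ is free on $z$ and $y$, and $\chi(z)=1$. The subgroup $U$ is free on $z^p$ and the elements $z^jyz^{-j}$ for $0\le j<p$. Here $z^p$ is the boundary loop of $\wt D$, and $z^jyz^{-j}$ is a loop about a lift $b_j$ of $b$. We have
\[
\wt T_u=\{o,b_0,\dots,b_{p-1}\},
\]
a set of $p+1$ points.

\subsection{Comparing the two filtrations}

\begin{proposition}\label{prop:contraction}
Let $\sigma\in\GT^1_p$ and $d\ge1$. If $\sigma_u|_U\in A_d(U)$, then $\sigma_u\in A_{d+1}(F)$.
\end{proposition}

\begin{proof}
Write $z=1+Z$ and $y=1+Y$ in $\F_p[[F]]$. Let $I$ and $I_U$ be the augmentation ideals of $\F_p[[F]]$ and $\F_p[[U]]$. The basis of $U$ described above satisfies
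\[
z^p-1=Z^p\equiv0,\qquad z^jyz^{-j}-1\equiv Y\pmod{I^2}.
\]
The ideal $I_U^k$ is topologically spanned by the products of at least $k$ of these elements, so
\[
I_U^k\subseteq\F_p\,Y^k+I^{k+1}\qquad\text{for all }k\ge1.
\]

By assumption, $e=\sigma_u(y)y^{-1}$ lies in $U_{d+1}$. Hence $e-1\equiv aY^{d+1}$ modulo $I^{d+2}$ for some $a\in\F_p$. Since $\sigma_u$ is special, $e$ is a commutator, so it is killed by the retraction $F\to\langle y\rangle$ that sends $z$ to $1$. This forces $a=0$, that is, $e\in F_{d+2}$. As $\sigma_u$ fixes $z$ by Lemma~\ref{lem:action}(c), it lies in $A_{d+1}(F)$.
\end{proof}

The following proposition goes in the opposite direction. It is here that the operad structure in arity $4$, and hence the pentagon equation, enters.

\begin{proposition}\label{prop:braided}
Let $\sigma\in\GT^1_p$ and $m\ge1$, and suppose that $\sigma_u\in A_m(F)$. Then $\sigma_{u,S}$ is $m$-braided for every subset $S\subseteq\wt T_u$ that contains $b_0$.
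\end{proposition}

We postpone its proof to Section~\ref{sec:braids}. When $S$ has two elements, the braid can be dispensed with.

\begin{corollary}\label{cor:twopoints}
In the situation of Proposition~\ref{prop:braided}, the automorphism $\sigma_{u,\{o,b_0\}}$ lies in $A_m$.
\end{corollary}

\begin{proof}
Write $\pi=\pi(\wt D,\{o,b_0\})$ and $\alpha=\sigma_{u,\{o,b_0\}}$. The group $\pi$ is obtained from $U$ by killing $z^jyz^{-j}$ for $0<j<p$, so it is free on $\zeta=z^p$ and $y$. Let $r\colon\pi\to\langle\zeta\rangle$ be the retraction that kills $y$. The composite $U\to\pi\to\langle\zeta\rangle$ is the restriction of the retraction $F\to\langle z\rangle$ that kills $y$, so it vanishes on $[F,F]$. By Lemma~\ref{lem:action}(b), we therefore have $\alpha(y)=gyg^{-1}$ with $r(g)=1$.

The pure braid group on two strands is generated by the boundary twist, which acts as conjugation by $\zeta^{\pm1}$. By Proposition~\ref{prop:braided}, there is an integer $c$ such that $\alpha$ followed by conjugation by $\zeta^c$ lies in $A_m$. Lemma~\ref{lem:centralizer} then gives $\zeta^cg\in\pi_m\langle y\rangle$, and applying $r$ shows that $\zeta^c\in\pi_m$. Conjugation by $\zeta^c$ thus lies in $A_m$, and hence so does $\alpha$.
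\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}, assuming Proposition~\ref{prop:braided}]
Put $G=\GT^1_p$ and
\[
G_d=\{\sigma\in G\mid \sigma_u|_U\in A_d(U)\}.
\]
These are open normal subgroups of $G$. Since $\sigma_u|_U$ is special, $G_1=G$, so they form a $p$-filtration. If $\sigma$ lies in every $G_d$, then $\sigma_u$ is the identity by Proposition~\ref{prop:contraction}, and so $\sigma=1$ by Lemma~\ref{lem:action}(d). In particular, $G$ is a pro-$p$ group.

By construction, $\gr G$ is a restricted Lie subalgebra of $\gr A(U)$. By Lemma~\ref{lem:braidlie}, so is $\gr P_{p+1}$, where we identify $P_{p+1}$ with $P(\wt D,\wt T_u)$. We claim that the first subalgebra is contained in the second.

Let $\sigma\in G_d$. By Proposition~\ref{prop:contraction}, $\sigma_u\in A_{d+1}(F)$. Proposition~\ref{prop:braided}, applied with $m=d+1$ and $S=\wt T_u$, therefore gives
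\[
\sigma_u|_U=\beta a,\qquad \beta\in P_{p+1},\quad a\in A_{d+1}(U).
\]
It follows that $\beta$ acts by an element of $A_d(U)$, and that $\sigma$ and $\beta$ have the same class in $A_d(U)/A_{d+1}(U)$. By Lemma~\ref{lem:braidlie}(a), this class lies in $\gr P_{p+1}$, which proves the claim.

Finally, fill in all points except $o$ and $b_0$. The automorphism $a$ is special, because $\sigma_u|_U$ and $\beta$ are, so it descends to an element of $A_{d+1}$. The same holds for $\sigma_u|_U$ by Corollary~\ref{cor:twopoints}, and hence for $\beta$. By Lemma~\ref{lem:braidlie}(a) again, the class of $\beta$ maps to zero in $\gr P_2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
The filtration just constructed satisfies the hypotheses of Corollary~\ref{cor:cd} with $n=p+1$. Hence $\cd\GT^1_p\le p-1$.

Cohomological $p$-dimension is subadditive in extensions and does not increase on passing to closed subgroups \cite[\S I.3.3]{Ser97}. The quotient $\GT_p/\GT^1_p$ is a closed subgroup of $\Z_p^\times$, which has cohomological $p$-dimension $1$ when $p$ is odd. When $p=2$, the same holds for the open subgroup $1+4\Z_2$. This proves Theorem~\ref{thm:A}.

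The composite of \eqref{eq:galois} with $\lambda$ is the $p$-adic cyclotomic character \cite{Iha94}. So $\Gal(\Omega_p/\Q(\mu_{p^\infty}))$ is a closed subgroup of $\GT^1_p$, which proves Theorem~\ref{thm:C}.
\end{proof}

\begin{remark}
The proof shows that the leading term of $\sigma$ on the cover always occurs strictly earlier than its leading term on the base. This relies on the identity $(1+Z)^p=1+Z^p$, and hence on the degree of the cover being a power of the characteristic. A cyclic cover of degree $p$ has $p+1$ punctures, which is why our bound grows with $p$.
\end{remark}

\section{Approximation by braids}\label{sec:braids}

It remains to prove Proposition~\ref{prop:braided}. We will enlarge the set $S$ one point at a time. The new point is first created next to $b_0$, where the action is described by operadic composition, and is then moved into position.

\subsection{Doubling a puncture}

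Let $S$ be a finite set of interior points of a disc $D$, let $b\in S$, and let $E$ be a small disc about $b$ containing no other point of $S$. Let $t\ne b$ be a second interior point of $E$. Choose an arc from the base point of $D$ to that of $E$, and let $y\in\pi(D,S)$ be the resulting loop about $b$. As before, we have homomorphisms
\[
\iota\colon\pi(D,S)\to\pi(D,S\cup\{t\}),\qquad
\kappa\colon\pi(E,\{t,b\})\to\pi(D,S\cup\{t\}),
\]
whose images together generate $\pi(D,S\cup\{t\})$ topologically.

Let $\bar\alpha$ and $\alpha'$ be automorphisms of $\pi(D,S)$ and $\pi(E,\{t,b\})$, and let $g\in\pi(D,S)$. We say that an automorphism $\alpha$ of $\pi(D,S\cup\{t\})$ is \emph{glued from} $(\bar\alpha,\alpha',g)$ if
\[
\bar\alpha(y)=gyg^{-1},\qquad \alpha\iota=\iota\bar\alpha,\qquad
\alpha(\kappa(\delta))=\iota(g)\,\kappa(\alpha'\delta)\,\iota(g)^{-1}
\]
for all $\delta\in\pi(E,\{t,b\})$. If $\alpha_i$ is glued from $(\bar\alpha_i,\alpha_i',g_i)$ for $i=1,2$, then $\alpha_1\alpha_2$ is glued from
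\begin{equation}\label{eq:compose}
\bigl(\bar\alpha_1\bar\alpha_2,\ \alpha_1'\alpha_2',\ \bar\alpha_1(g_2)\,g_1\bigr).
\end{equation}

\begin{lemma}\label{lem:glue}
Suppose that $\alpha$ is glued from $(\bar\alpha,\alpha',g)$, where $\bar\alpha$ is $m$-braided and $\alpha'\in A_m$. Then $\alpha$ is $m$-braided.
\end{lemma}

\begin{proof}
Choose $\bar\beta\in P(D,S)$ such that $\bar\beta\bar\alpha\in A_m$, and represent it by a homeomorphism that is the identity on $E$. This homeomorphism defines a braid $\beta\in P(D,S\cup\{t\})$. It is glued from $(\bar\beta,\id,e)$, where $e$ is the loop formed by the chosen arc and its image. After replacing $\alpha$ by $\beta\alpha$, we may therefore assume by \eqref{eq:compose} that $\bar\alpha\in A_m$.

Then $gyg^{-1}y^{-1}\in\pi(D,S)_{m+1}$. By Lemma~\ref{lem:centralizer}, there is an integer $c$ such that $gy^{-c}\in\pi(D,S)_m$. The Dehn twist $\theta$ about $\partial E$, suitably oriented, is a pure braid glued from $(\id,\id,y)$. By \eqref{eq:compose}, the automorphism $\alpha\theta^{-c}$ is glued from
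\[
(\bar\alpha,\ \alpha',\ \bar\alpha(y)^{-c}g)=(\bar\alpha,\ \alpha',\ gy^{-c}).
\]
We may thus assume in addition that $g\in\pi(D,S)_m$.

Now work modulo $\pi(D,S\cup\{t\})_{m+1}$. The automorphism $\alpha$ fixes the image of $\iota$, since $\bar\alpha\in A_m$. It fixes the image of $\kappa$, since $\alpha'\in A_m$ and $\iota(g)$ is central in this quotient. Hence $\alpha\in A_m$.
\end{proof}

\subsection{Moving a puncture on the cover}

Fix $\sigma\in\GT^1_p$ and $m\ge1$. Besides $u=(o\,b)$, we use the two words
\[
w_b=(o\,(t\,b))=u\circ_b(t\,b),\qquad w_o=((o\,t)\,b)=u\circ_o(o\,t).
\]
We keep the points $o$ and $b$ of $D$ in the same position for all three words, and place $t$ in a small disc about $b$ or about $o$, respectively. All three words then give rise to the same cover $\wt D$.

The preimage of the small disc about $b$ consists of $p$ disjoint discs $E_{b_j}$, each containing $b_j$ and one lift of $t$. The preimage of the small disc about $o$ is a single disc $E_o$, which for the word $w_o$ contains $o$ and all $p$ lifts of $t$. We write $t_0$ for the lift of $t$ in $E_{b_0}$.

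\begin{lemma}\label{lem:move}
Let $v,v'\in\{w_b,w_o\}$ and $S\subseteq\wt T_u$. Let $t_1\in\wt T_v$ and $t_2\in\wt T_{v'}$ be lifts of $t$. If $\sigma_{v,S\cup\{t_1\}}$ is $m$-braided, then so is $\sigma_{v',S\cup\{t_2\}}$.
\end{lemma}

\begin{proof}
Choose a path from $t_1$ to $t_2$ in the interior of $\wt D\setminus\wt T_u$. Its image in $D$ defines a braid $\gamma\colon v\to v'$ in which only $t$ moves. Represent $\gamma$ by the end of an isotopy of $D$ that fixes $\partial D$, $o$ and $b$ and moves $t$ along this path. Lifting the isotopy gives a homeomorphism $\wt\gamma$ of $\wt D$ that fixes $\partial\wt D$ and $\wt T_u$ pointwise and sends $t_1$ to $t_2$. It induces the restriction of $\gamma_*$ to $\ker\chi$.

By Lemma~\ref{lem:action}(a), we have
\begin{equation}\label{eq:transport}
\sigma_{v'}=\gamma_*\,h_*\,\sigma_v\,\gamma_*^{-1},
\end{equation}
where $h$ is a limit of elements of the commutator subgroup of the discrete group $P(D,T_v)$.

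Every element of $P(D,T_v)$ lifts uniquely to a mapping class of $(\wt D,\wt T_v)$ that fixes the boundary. This lift commutes with the deck transformations, so it acts on the fibres over $t$ and $b$ by translations. The resulting homomorphism from $P(D,T_v)$ to the permutation group of $\wt T_v$ has abelian image. Hence the elements of the commutator subgroup lift to \emph{pure} braids. It follows that $h_*$ induces an automorphism $\wt h$ of $\pi(\wt D,S\cup\{t_1\})$ which is a limit of pure braids, and is therefore $m$-braided.

Restricting \eqref{eq:transport} to $\ker\chi$ and filling in punctures, we obtain
\[
\sigma_{v',S\cup\{t_2\}}=\wt\gamma_*\,\wt h\,\sigma_{v,S\cup\{t_1\}}\,\wt\gamma_*^{-1}.
\]
The right-hand side is the transport of an $m$-braided automorphism along a homeomorphism, so it is $m$-braided.
\end{proof}

\begin{lemma}\label{lem:replace}
Let $S\subseteq\wt T_u$ and $c\in\wt T_u\setminus S$. Put $v=w_o$ if $c=o$ and $v=w_b$ otherwise, and let $t_c\in\wt T_v$ be a lift of $t$ that lies in $E_c$. If $\sigma_{v,S\cup\{t_c\}}$ is $m$-braided, then so is $\sigma_{u,S\cup\{c\}}$.
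\end{lemma}

\begin{proof}
The homomorphism $\iota\colon\pi(u)\to\pi(v)$ is compatible with $\chi$, and it commutes with $\sigma$ by Lemma~\ref{lem:action}(b). Consider the composite
\[
U\xrightarrow{\ \iota\ }\pi(\wt D,\wt T_v)\longrightarrow\pi(\wt D,S\cup\{t_c\}).
\]
It is induced by the inclusion of the complement of the lifted small discs. The disc $E_c$ meets $S\cup\{t_c\}$ only in $t_c$, and it meets $S\cup\{c\}$ only in $c$. Outside $E_c$, these two sets agree. The composite is therefore the filling map $U\to\pi(\wt D,S\cup\{c\})$, followed by the isomorphism induced by a homeomorphism that is supported in $E_c$ and sends $c$ to $t_c$. Since the filling map is surjective, this isomorphism intertwines $\sigma_{u,S\cup\{c\}}$ and $\sigma_{v,S\cup\{t_c\}}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:braided}]
We use induction on the size of $S$. If $S=\{b_0\}$, then $\sigma_{u,S}$ is a special automorphism of a procyclic group, so it is the identity. Now suppose that $b_0\in S$ and that $\sigma_{u,S}$ is $m$-braided, and let $c\in\wt T_u\setminus S$.

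Apply Lemma~\ref{lem:action}(b) to $w_b=u\circ_b(t\,b)$, using the arc that defines $y=x_b$. The lift of this arc starting at the base point of $\wt D$ ends on $E_{b_0}$. So $\kappa$ takes values in $\ker\chi$, and it is induced by the inclusion of $E_{b_0}\setminus\{t_0,b_0\}$. The element $g$ provided by that lemma lies in $[F,F]\subseteq U$. Restricting to $\ker\chi$ and filling in punctures, we find that $\sigma_{w_b,S\cup\{t_0\}}$ is glued from
\[
\bigl(\sigma_{u,S},\ \sigma_{(t\,b)},\ \bar g\bigr),
\]
where $\bar g$ is the image of $g$ in $\pi(\wt D,S)$.

The words $(t\,b)$ and $u$ differ only in the names of their letters, so $\sigma_{(t\,b)}\in A_m$ by hypothesis. Lemma~\ref{lem:glue} now shows that $\sigma_{w_b,S\cup\{t_0\}}$ is $m$-braided. With $v$ and $t_c$ as in Lemma~\ref{lem:replace}, it follows from Lemma~\ref{lem:move} that $\sigma_{v,S\cup\{t_c\}}$ is $m$-braided. By Lemma~\ref{lem:replace}, so is $\sigma_{u,S\cup\{c\}}$. This completes the induction, and with it the proofs of Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.
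\end{proof}

\end{document}
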